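\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{enumitem}
\usepackage{a4wide}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem*{bhc}{Boone--Higman conjecture}
\newtheorem*{precise}{Theorem~A (precise version)}
\theoremstyle{definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dia}{{\diamond}}
\newcommand{\newword}[1]{\textbf{#1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\cd}{cd}
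\setlist[enumerate]{label=\textup{(\roman*)}}
\numberwithin{equation}{section}

\begin{document}

\title{Boone--Higman embeddings into simple groups of type $\F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every group of type $\F$ with solvable word problem embeds in a simple group of type $\F$, of the same cohomological dimension if that is at least $2$. In fact, every finitely generated group $G$ with solvable word problem embeds in a simple group whose classifying space is obtained from that of $G$ by attaching finitely many $1$-cells and $2$-cells. The recent proof of the Boone--Higman conjecture by OpenAI produces simple groups that contain every finite group and have infinite dimension. Our construction leads to another proof, which creates no new torsion and preserves finiteness of the dimension. In particular, the conjecture holds within the class of torsion-free groups. It also follows that torsion-free finite index subgroups of $\Aut(F_n)$, $\Out(F_n)$ and mapping class groups embed in simple groups of type $\F$, and that such simple groups exist in every dimension at least $2$. This answers a question of Amir and Lazarovich.
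\end{abstract}

\maketitle
\thispagestyle{empty}

\section*{Introduction}

The \newword{Boone--Higman conjecture} \cite{BH74} proposes an algebraic characterization of the groups with solvable word problem.

\begin{bhc}
If a finitely generated group has solvable word problem, then it is isomorphic to a subgroup of a finitely presented simple group.
\end{bhc}

The converse is due to Kuznetsov \cite{Kuz58}. For a long time the conjecture was verified one family at a time; see the survey \cite{BBMZ}. Belk, Fournier-Facio, Hyde and Zaremsky \cite{BFFHZ26} proved it for $\Aut(F_n)$, and hence for braid groups and mapping class groups of punctured surfaces. Two preprints of OpenAI from September 2026 prove it in full \cite{OAI1}, and show that the simple group can be taken of type $\F_\infty$ \cite{OAI2}. In these three papers the simple group is a twisted Brin--Thompson group \cite{BZ22}. Such a group contains Thompson's group $V$, and therefore contains every finite group and a free abelian group of infinite rank. So the embedding retains no information about the torsion or the dimension of the original group.

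Our first main result shows that this loss can be avoided. A group is of \newword{type $\boldsymbol{\F}$} if it has a finite classifying space, and of \newword{type $\boldsymbol{\F_n}$}, for $n\le\infty$, if it has one with finitely many cells in each finite dimension up to $n$. We write $\cd$ for cohomological dimension.

\begin{mainthm}\label{thm:typeF}
Every group $G$ of type $\F$ with solvable word problem embeds in a simple group $\Gamma$ of type $\F$ with $\cd\Gamma=\max\{\cd G,2\}$.
\end{mainthm}

The hypothesis on the word problem is necessary, and the dimension is the least possible. For the groups studied in \cite{BFFHZ26} and their relatives we obtain the following.

\begin{maincor}\label{cor:examples}
Let $G$ be $\Aut(F_n)$, $\Out(F_n)$, or the mapping class group of an orientable surface of finite type, closed or not.
\begin{itemize}
\item The group $G$ embeds in a simple group $\Gamma$ of type $\F_\infty$ and of finite rational cohomological dimension, such that every finite subgroup of $\Gamma$ is conjugate into $G$. For $G=\Aut(F_n)$ with $n\ge2$ we have $\cd_\Q\Gamma=2n-2$.\smallskip
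\item Every torsion-free finite index subgroup of $G$ embeds in a simple group of type $\F$. So do all braid groups and all torsion-free hyperbolic groups.
\end{itemize}
\end{maincor}

The simple groups that arise are new even when $G$ is abelian. The Burger--Mozes groups \cite{BM00} are simple of type $\F$ and have dimension $2$. Fournier-Facio and Sun \cite{FFS25} embedded every countable group of dimension at least $2$ in a finitely \emph{generated} simple group of the same dimension. Amir and Lazarovich \cite[Question~7.1]{AL26} asked whether a finitely \emph{presented} simple group can have dimension other than $2$ or $\infty$.

\begin{maincor}\label{cor:dim}
For every $d\ge2$ there is a simple group of type $\F$ and cohomological dimension $d$.
\end{maincor}

\medskip

All of this follows from a relative statement, in which $G$ is only assumed to be finitely generated.

\begin{precise}
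Let $G$ be a finitely generated group with solvable word problem, and let $BG$ be a $K(G,1)$-complex. Then $G$ embeds in an infinite simple group $\Gamma$ such that:
\begin{enumerate}
\item A $K(\Gamma,1)$-complex can be obtained from $BG$ by attaching finitely many $1$-cells and $2$-cells.\smallskip
\item Every finite subgroup of $\Gamma$ is conjugate into $G$.
\end{enumerate}
In particular, if $G$ is of type $\F$ or $\F_n$ then so is $\Gamma$, and $\cd_R\Gamma\le\max\{\cd_RG,2\}$ for every coefficient ring $R$.
\end{precise}

For groups that are not finitely presented we combine this with a version of Higman's embedding theorem, which costs at most one dimension when $\cd G\ge 2$.

\begin{mainthm}\label{thm:general}
Every finitely generated group $G$ with solvable word problem embeds in a finitely presented simple group $\Gamma$ such that every finite subgroup of $\Gamma$ is conjugate into $G$ and $\cd\Gamma\le\max\{\cd G+1,3\}$. Consequently, a finitely generated group
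\begin{enumerate}
\item embeds in a torsion-free finitely presented simple group if and only if it is torsion-free and has solvable word problem;\smallskip
\item embeds in a finitely presented simple group of finite cohomological dimension if and only if it has finite cohomological dimension and solvable word problem.
\end{enumerate}
\end{mainthm}

We do not know whether ``finitely presented'' can be improved to ``type $\F$'' in (ii), or to ``type $\F_\infty$'' in (i); see Questions~\ref{q:F} and~\ref{q:Finfty}. In particular, we do not recover the result of \cite{OAI2} for groups that are not already of type $\F_\infty$.

\medskip

The group $\Gamma$ is an amalgam of two copies of an ascending HNN extension $A$ of a group $P$. The group $P$ contains a copy of itself, together with a machine that makes finitely many relations imply a computable list of relations $hz_ph^{-1}=z_q$. Here $h$ lies in the inner copy of $P$, and the $z_n$ generate a free group. Such a relation is consistent only if $h$ avoids a certain subgroup, so the machine has to solve decision problems about the group that it helps to define.

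We handle this with Kleene's recursion theorem, using long code words to make recursive calls shorter. This device, and the use of a mapping torus, appear in \cite{OAI1} in the setting of monoids and algebras. We use no result of \cite{OAI1,OAI2}. The encoding of machines by HNN extensions follows Higman \cite{Hig61} and Aanderaa--Cohen \cite{AC80}, with Conway's arithmetization \cite{Con72}. The closest precedent for the control on classifying spaces is Sapir's aspherical Higman embedding \cite{Sap14}. The new ingredients are a way to attach the machine to an arbitrary group without raising its dimension, and an amalgam that takes the place of the twisted Brin--Thompson group.

\medskip

Section~\ref{sec:machine} builds the machine group, and Section~\ref{sec:ext} describes two ways of enlarging a group. Section~\ref{sec:self} iterates them to produce $P$. We prove Theorem~\ref{thm:typeF} in Section~\ref{sec:main}, Theorem~\ref{thm:general} in Section~\ref{sec:rope}, and the corollaries in Section~\ref{sec:examples}.

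\section{Groups from counter machines}\label{sec:machine}

Throughout, $0\in\N$. We freely use the normal form theorems for amalgams and HNN extensions \cite[Chapter~IV]{LS77}. We also use Whitehead's theorem that a graph of aspherical complexes with $\pi_1$-injective edge maps is aspherical \cite{SW79}. When an edge group is free, the corresponding edge space amounts to one $2$-cell for each element of a basis.

A \newword{star} is the fundamental group of a tree of groups with a \newword{center} $V$ and \newword{leaves} $V_e$, each amalgamated with $V$ along a subgroup $U_e$. Every element is represented by a \newword{reduced word}
\[
g_0l_1g_1\cdots l_kg_k,\qquad g_i\in V,\quad l_i\in V_{e_i}\setminus U_{e_i},\quad g_i\notin U_{e_i}\text{ if }e_i=e_{i+1}.
\]
The element determines the sequence $e_1,\dots,e_k$, and it determines each $g_i$ up to multiplication by elements of the adjacent edge groups. We can compute reduced words if we can solve the word problem in the vertex groups, recognize elements of the edge groups, and rewrite them across an edge. The uniqueness statement gives the following.

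\begin{observation}\label{obs:star}
Suppose that $V$ is free with basis $\Lambda$ and that each $U_e$ is generated by a subset $\Lambda_e\subseteq\Lambda$. Let $\mathcal E'$ be a set of leaves, and let $\Lambda'\subseteq\Lambda$ contain $\Lambda_e$ for all $e\in\mathcal E'$. Then $\Lambda'$ and these leaves generate the star with center $F(\Lambda')$ and these leaves. A reduced word represents an element of this subgroup if and only if all $e_i$ lie in $\mathcal E'$ and all $g_i$ lie in $F(\Lambda')$.
\end{observation}

Let $\Sigma=\{a^{\pm1},b^{\pm1},c^{\pm1}\}$, and let $\dia$ and $*$ be two more symbols. A \newword{labeling} is a primitive recursive function $\lambda\colon\N\to\Sigma\cup\{\dia,*\}$ that takes the value $*$ infinitely often. It is always given by a primitive recursive description. Let $J$ consist of the symbols $s$ and $s'$ for $s\in\Sigma\cup\{\dia\}$, and set
\[
S_s=\lambda^{-1}(s),\qquad S_{s'}=S_s+1.
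\]

\begin{proposition}\label{prop:machine}
From a labeling $\lambda$ one can compute a finite presentation of a group $K$, elements $\eta$ and $z_n$ $(n\in\N)$ of $K$, finite bases of free subgroups $L_j\le K$ $(j\in J)$, and isomorphisms $\tau_s\colon L_s\to L_{s'}$, such that:
\begin{enumerate}
\item The presentation complex of $K$ is aspherical, and $\eta z_n\eta^{-1}=z_{n+1}$ for all $n$.\smallskip
\item The $z_n$ freely generate a subgroup $W$. We have $z_n\in L_j$ for $n\in S_j$, and $\tau_s(z_n)=z_{n+1}$ for $n\in S_s$.\smallskip
\item The subgroup $L$ generated by $W$ and the $L_j$ is the star with center $W$, leaves $L_j$, and edge groups $U_j=\langle z_n\mid n\in S_j\rangle$.\smallskip
\item The word problem in $K$, membership of $L$ in $K$, and membership of $U_j$ in $L_j$ are decidable, by algorithms computable from $\lambda$.
\end{enumerate}
\end{proposition}

Once we know that an element lies in $L$ or $U_j$, we can write it in the generators of that subgroup by searching.

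\begin{proof}
\emph{The machines.} A counter machine has finitely many states and finitely many counters with values in $\N$. Its next move depends only on the state and on which counters vanish. A move changes the state, and changes at most one counter by $\pm1$.

Primitive recursive functions are computed by loop programs \cite{MR67}. Implement each loop with a private counter that is set on entry and is afterwards only decremented. By induction on the nesting depth, the resulting machine halts from \emph{every} configuration. So for each $s\in\Sigma\cup\{\dia\}$ we can construct a machine that halts from every configuration, and whose run from $(\mathsf{start};n,0,\dots,0)$ ends at
\[
(\mathsf{yes};0,0,\dots,0)\ \text{ if }n\in S_s,\qquad(\mathsf{no};n,0,\dots,0)\ \text{ if }n\notin S_s.
\]
Take two copies $\mathfrak M_s$ and $\mathfrak M_{s'}$ of it. We may assume that all the $\mathfrak M_j$ have $r+1$ counters and that their sets of states are disjoint. Introduce one new state $\mathsf{pub}$, shared by all the machines, and call the configurations $(\mathsf{pub};n,0,\dots,0)$ \newword{public}. Add to $\mathfrak M_s$ and to $\mathfrak M_{s'}$, respectively, the input moves
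\begin{align*}
(\mathsf{pub};n,0,\dots,0)&\longmapsto(\mathsf{start}_s;n,0,\dots,0),\\
(\mathsf{pub};n+1,0,\dots,0)&\longmapsto(\mathsf{start}_{s'};n,0,\dots,0).
\end{align*}
No move leads to the state $\mathsf{pub}$.

Let $\mathcal G_j$ be the graph whose vertices are the configurations in the states of $\mathfrak M_j$ other than $\mathsf{pub}$, together with the public configurations, and whose edges are the moves of $\mathfrak M_j$. Each vertex has at most one outgoing edge and every run is finite. Hence $\mathcal G_j$ is a forest, and each of its trees has a unique terminal vertex. Public vertices have degree at most one. The \newword{accepting tree}, which ends at $(\mathsf{yes}_j;0,\dots,0)$, contains exactly the public vertices with $n\in S_j$. Every other tree contains at most one public vertex.

\medskip

\emph{The rules.} Number the states $0,\dots,\beta-1$ with $\mathsf{pub}=0$. Let $2=\pi_0<\dots<\pi_r$ be primes, with product $\Pi$. Identify a configuration $(q;n_0,\dots,n_r)$ with the integer $\beta k+q$, where $k=\pi_0^{n_0}\cdots\pi_r^{n_r}$. The residue of $k$ modulo $\Pi$ determines which counters vanish. So the non-input moves of $\mathfrak M_j$ are given by finitely many maps
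\[
\beta k+q\longmapsto\beta\mu k+q',\qquad\mu\in\{1,\pi_i,\pi_i^{-1}\},
\]
where in each map $k$ ranges over one residue class modulo $\Pi$. The input moves are given by the maps $\beta k\mapsto\beta k+\mathsf{start}_s$ and $2\beta k\mapsto\beta k+\mathsf{start}_{s'}$, one for each residue class of $k$ prime to $\pi_1\cdots\pi_r$.

We call all these maps \newword{rules}. Each is a bijection between two residue classes, of the form
\[
f(m_0+mi)=m_0'+m'i\qquad(i\in\Z),
\]
and both $f$ and $f^{-1}$ send configurations to configurations. The rules of $\mathfrak M_s$ correspond bijectively to those of $\mathfrak M_{s'}$. The run of $\mathfrak M_s$ from the $n$th public configuration and the run of $\mathfrak M_{s'}$ from the $(n+1)$st use corresponding rules.

\medskip

\emph{The group.} In the free group $F(y,\zeta)$ set $\zeta_k=y^k\zeta y^{-k}$. These elements freely generate a subgroup $V$. For each rule $f$, adjoin a stable letter $\theta_f$ with relations
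\[
\theta_fy^m\theta_f^{-1}=y^{m'},\qquad\theta_f\zeta_{m_0}\theta_f^{-1}=\zeta_{m_0'}.
\]
Adjoin one more stable letter $\eta$ in the same way, for the map $\beta k\mapsto2\beta k$ on $\beta\Z$. This defines $K$. It is a multiple HNN extension of a free group along subgroups of rank $2$, so its presentation complex is aspherical and its word problem is solvable. We have $\langle y^m,\zeta_{m_0}\rangle\cap V=\langle\zeta_k\mid k\equiv m_0\bmod m\rangle$, and $\theta_f\zeta_k\theta_f^{-1}=\zeta_{f(k)}$ for such $k$. Setting $z_n=\zeta_{\beta2^n}$ gives (i).

Let $I\subseteq\Z$ be the set of vertices of all accepting trees and of all trees containing a public vertex. It is invariant under the rules and their inverses. It is also decidable, since we can run a machine to its terminal vertex. By Britton's lemma, the subgroup generated by the $\theta_f$ and the $\zeta_k$ with $k\in I$ has a presentation with one relation $\theta_f\zeta_k\theta_f^{-1}=\zeta_{f(k)}$ for each edge of these trees.

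In the accepting tree of $\mathcal G_j$, use the edges that avoid public vertices to eliminate every non-public generator except the terminal one, which we call $\zeta^{(j)}$. In each other tree, use all the edges to eliminate the non-public generators. The remaining generators are the $z_n$, the $\zeta^{(j)}$ and the $\theta_f$. The remaining relations are
\begin{equation}\label{eq:leaf}
z_n=\omega_{j,n}\,\zeta^{(j)}\,\omega_{j,n}^{-1}\qquad(j\in J,\ n\in S_j),
\end{equation}
where the word $\omega_{j,n}$ in the stable letters of $\mathfrak M_j$ records the run from the $n$th public configuration.

Let $L_j$ be generated by $\zeta^{(j)}$ and the stable letters of $\mathfrak M_j$. For fixed $j$ the $\omega_{j,n}$ are distinct reduced words. So the right-hand sides of \eqref{eq:leaf} are independent in the free group on these generators, and the presentation is that of the star in (iii). The correspondence between the rules defines $\tau_s$, and (ii) follows. By following a word through the accepting tree we can decide whether it is one of the $\omega_{j,n}$. This decides membership of $U_j$ in $L_j$.

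Finally, take an element of $K$ in Britton-reduced form $g_0\theta^{\pm1}g_1\cdots$. If it lies in $\langle V,\{\theta_f\}\rangle$, then it also has a reduced form with all $g_i\in V$. In that case $\eta$ does not occur, and the exponent sum of $y$ in $g_0$ is a multiple of the relevant modulus. We can then push this power of $y$ through the first stable letter and repeat, and at the end no power of $y$ may remain. This decides membership in $\langle V,\{\theta_f\}\rangle$. That group retracts onto $L$ by killing the $\zeta_k$ with $k\notin I$. An element lies in $L$ exactly when the retraction fixes it, which completes (iv).
\end{proof}

\section{Two extensions}\label{sec:ext}

Our first extension compresses a group into three generators, as in \cite{HNN49}. Let $H$ be a group generated by $X=\{x_1,\dots,x_k\}$. Set $\alpha_i=a^ib^8a^{-i}\in F(a,b)$, and define
\[
\Xi(H)=\langle H,a,b,c\mid c\alpha_ic^{-1}=x_i\alpha_i\ \ (1\le i\le k)\rangle.
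\]
The $\alpha_i$ are independent, and hence so are the $x_i\alpha_i$. Thus $\Xi(H)$ is an HNN extension of $H*F(a,b)$ along a free group of finite rank. It is generated by the non-trivial elements $a,b,c$.

\begin{lemma}\label{lem:xi}
There is an algorithm, with an oracle for the word problem of $H$, that takes a word over $\Sigma$ of length $\ell$ and decides whether it represents an element of $H$ in $\Xi(H)$. If so, it returns a word over $X$ of length at most $\ell/8$ for this element, and decides whether it is trivial. All oracle queries have length at most $\ell/4$.
\end{lemma}

\begin{proof}
Let $\rho\colon\Xi(H)\to F(a,b)$ be the retraction killing $H$ and $c$. For $f\in\langle\alpha_1,\dots,\alpha_k\rangle$, write $f$ as a reduced word in the $\alpha_i$, and let $\hat f$ be the result of replacing each $\alpha_i$ by $x_i\alpha_i$. Then $\hat f$ has at most $|f|/8$ letters from $X^{\pm1}$. An element $g\in H*F(a,b)$ lies in one of the two associated subgroups if and only if $f=\rho(g)$ lies in $\langle\alpha_1,\dots,\alpha_k\rangle$ and $g=f$ or $g=\hat f$, respectively.

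Now perform Britton reductions. Each one replaces the part of the word that came from some subword $\xi$ of the input by $f$ or $\hat f$, where $f=\rho(\xi)$. These subwords are nested or disjoint. So the current word always has at most $\ell/8$ letters from $X^{\pm1}$, and each test involves at most $\ell/4$ of them. Computing a normal form in $H*F(a,b)$ only requires queries made out of these letters.
\end{proof}

\subsection{Attaching the machine}

Fix a labeling $\lambda$ and the data of Proposition~\ref{prop:machine}. A \newword{block} is a maximal interval $[p,q]\subset\N$ such that $\lambda(n)\in\Sigma$ for $p\le n<q$. The blocks partition $\N$. For $m\le n$ in the same block, set
\[
w(n,m)=\lambda(n-1)\cdots\lambda(m),\qquad w(m,n)=w(n,m)^{-1}.
\]
The \newword{block word} of $[p,q]$ is $w(q,p)$, and the \newword{length} of the block is $q-p$. Call a group $M$ generated by $a,b,c$ \newword{good} if these generators are non-trivial and every block word is geodesic in $M$. Our second extension is
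\begin{equation}\label{eq:omega}
\Omega(M)=\langle K,M\mid sls^{-1}=\tau_s(l)\ \text{ for }s\in\Sigma\text{ and }l\text{ in the basis of }L_s\rangle.
\end{equation}
It retracts onto $M$, whether or not $M$ is good. The finitely many relations in \eqref{eq:omega} imply that
\begin{equation}\label{eq:lines}
w(n,m)\,z_m\,w(n,m)^{-1}=z_n\qquad\text{for $m,n$ in the same block.}
\end{equation}

Assume now that $M$ is good. We describe $\Omega(M)$ explicitly. A \newword{line} is a class $[h,n]$ of pairs in $M\times\N$ under the equivalence relation $(h,n)\sim(h\,w(n,m),m)$. The group $M$ acts freely on the set $\Lambda$ of lines. Since $M$ is good, the map $n\mapsto[h,n]$ is injective for each $h$.

Let $J_0=\Sigma\cup\{\dia,\dia'\}$. Let $Q$ be the star with center $F(\Lambda)$ and with a leaf $L_{h,j}\cong L_j$ for each $h\in M$ and $j\in J_0$, attached by $z_n\mapsto[h,n]$ for $n\in S_j$. For $h\in M$, let $L^h\le Q$ be generated by
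\[
[h,n]\ \ (n\in\N),\qquad L_{h,j}\ \ (j\in J_0),\qquad L_{hs,s}\ \ (s\in\Sigma).
\]
The listed leaves are distinct, and $[hs,n]=[h,n+1]$ for $n\in S_s$. So Observation~\ref{obs:star} shows that $L^h$ is a copy of $L$, in which $L_{s'}$ corresponds to $L_{hs,s}$ through $\tau_s^{-1}$. Let $\widehat K$ be the star with center $Q$ and leaves $K_h\cong K$ $(h\in M)$, attached along the subgroups $L^h$. The group $M$ acts on $Q$ and $\widehat K$ by translating the indices.

\begin{lemma}\label{lem:omega}
If $M$ is good then:
\begin{enumerate}
\item $\Omega(M)=\widehat K\rtimes M=K*_LB$, where $B=Q\rtimes M$. The group $B$ is the star with center $M*F(z_p\mid p\text{ is the left end of a block})$ and leaves $L_j$ $(j\in J_0)$.\smallskip
\item Attaching the $2$-cells of \eqref{eq:omega} to the wedge of a $K(M,1)$-complex $BM$ and the presentation complex of $K$ gives a $K(\Omega(M),1)$-complex.
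\end{enumerate}
\end{lemma}

\begin{proof}
The relations \eqref{eq:omega} hold in $\widehat K\rtimes M$ when $K$ is identified with $K_1$. By \eqref{eq:lines}, there is an inverse homomorphism sending $K_h$ to $hKh^{-1}$, the leaf $L_{h,j}$ to $hL_jh^{-1}$, and $[h,n]$ to $hz_nh^{-1}$. The remaining claims in (i) hold because $M$ acts freely on the lines and on the leaves of both stars.

For (ii), let $Y_L$ be the aspherical presentation complex of $L$ with relations \eqref{eq:leaf}, and call its $2$-cells $(j,n)$. Let $Y$ be obtained from $Y_L\vee BM$ by attaching the cells of \eqref{eq:omega}. These new cells cancel against the bases of the $L_{s'}$, for $s\in\Sigma$. After this cancellation, slide each cell $(s',n+1)$ over the cell $(s,n)$, so that it reads $z_{n+1}=sz_ns^{-1}$. Within each block, the resulting cells cancel against all the $z_n$ except the first. What is left is the standard complex of the star $B$, so $Y$ is a $K(B,1)$.

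The complex in (ii) is the homotopy pushout of $Y$ and the presentation complex of $K$ along $Y_L$. Both maps from $Y_L$ are $\pi_1$-injective by (i), so this complex is aspherical.
\end{proof}

The next lemma is the reason for requiring block words to be geodesic.

\begin{lemma}\label{lem:alg}
From $\lambda$ one can compute an oracle algorithm with the following property. Let $M$ be good, and let the oracle solve its word problem. Given a word of length $\ell\ge1$ in the generators of $\Omega(M)$, the algorithm writes it as $\nu h$, with $\nu\in\widehat K$ and $h\in M$, and decides whether it is trivial. It also decides whether $\nu\in Q$, and if so returns a reduced word for $\nu$ in $Q$.

In this reduced word each line is given as $[h_i,n]$, and each leaf as $L_{h_i,j}$ or $L_{h_is,s}$. The elements $h$ and $h_i$ are given by words of length at most $\ell$. All oracle queries have length at most $2\ell$.
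\end{lemma}

\begin{proof}
Write the input as $k_0s_1k_1\cdots s_rk_r$ with $k_i\in K$ and $s_i\in\Sigma$, and set $h_i=s_1\cdots s_i$. Then $h=h_r$, and $\nu$ is the product of the elements $k_i\in K_{h_i}$. We reduce $\nu$ in the star $\widehat K$. Every element of $Q$ that arises lies in the subgroup generated by the $L^{h_i}$, so it involves only lines and leaves of the stated forms.

To reduce such an element in $Q$, and to test by Observation~\ref{obs:star} whether it lies in some $L^{h_i}$, we need Proposition~\ref{prop:machine}(iv) and the answers to two kinds of questions. The first kind asks whether $h_i=h_{i'}$, or whether $h_is=h_{i'}$. These are queries of length at most $\ell+1$. The second kind asks for the index $n'$, if there is one, such that $[h_i,n]=[h_{i'},n']$. This equation says that $n$ and $n'$ lie in the same block and $w(n,n')=h_i^{-1}h_{i'}$. As $w(n,n')$ is geodesic, it forces $|n-n'|\le\ell$. So there are finitely many candidates for $n'$, and each is tested by a query of length at most $2\ell$.
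\end{proof}

We have not yet used the leaves labeled by $\dia$. They will form part of the amalgamated subgroup. Set $D=\langle L_\dia,L_{\dia'}\rangle\le K$. Note that every $n\in S_\dia$ is the right end of its block, and every $n\in S_{\dia'}$ is the left end of its block.

\begin{lemma}\label{lem:sub}
Let $M$ be good and let $E\le M$. Let $Q(E)\le Q$ be generated by the leaves $L_{h,\dia}$ and $L_{h,\dia'}$ with $h\in E$. Then $\langle D,E\rangle=Q(E)\rtimes E$. If $\lambda$ has no two consecutive values $\dia$, and no non-empty block word represents an element of $E$, then $\langle D,E\rangle=L_\dia*L_{\dia'}*E$.
\end{lemma}

\begin{proof}
The first claim follows from Lemma~\ref{lem:omega}(i). By Observation~\ref{obs:star}, $Q(E)$ is the star with the given leaves whose center is free on the lines
\begin{equation}\label{eq:QE}
[h,n],\qquad h\in E,\quad n\in S_\dia\cup S_{\dia'}.
\end{equation}
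Suppose that $[h,n]=[h',n']$ for two such pairs. If $n\ne n'$ then these are the two ends of a block, whose word represents $(h^{-1}h')^{\pm1}\in E$. This is excluded, so $n=n'$ and $h=h'$. Moreover $S_\dia\cap S_{\dia'}=\emptyset$. Thus the center is the free product of the edge groups, and $Q(E)$ is the free product of its leaves. The group $E$ permutes the leaves freely with two orbits, which gives the second claim.
\end{proof}

\section{The self-embedding}\label{sec:self}

Fix a group $G$, a finite generating set for it, and an algorithm for its word problem. Given a labeling $\lambda$, let $X=\{x_1,\dots,x_k\}$ consist of the generators of $K$, the generators of $G$, the letters $a,b,c$, and three new letters $v_1,v_2,v_3$. Define
\[
M_0=F(a,b,c),\qquad P_i=\Omega(M_i)*G*F(v_1,v_2,v_3),\qquad M_{i+1}=\Xi(P_i),
\]
where each $P_i$ is generated by $X$, and $\Xi$ uses fresh copies of $a,b,c$.

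Let $\varphi$ be the endomorphism of $F(X)$ given by $\varphi(x_i)=c\alpha_ic^{-1}\alpha_i^{-1}$. For any set of relators $\mathcal R$ we have $\Xi(\langle X\mid\mathcal R\rangle)=\langle a,b,c\mid\varphi(\mathcal R)\rangle$. So if $P_0=\langle X\mid\mathcal R\rangle$, then
\[
M_i=\langle a,b,c\mid\varphi(\mathcal R),\dots,\varphi^i(\mathcal R)\rangle,\qquad P_i=\langle X\mid\mathcal R,\varphi(\mathcal R),\dots,\varphi^i(\mathcal R)\rangle.
\]
Let $M$ and $P$ be the direct limits of these two sequences of quotients. Comparing presentations, we see that
\begin{equation}\label{eq:fix}
M=\Xi(P),\qquad P=\Omega(M)*G*F(v_1,v_2,v_3).
\end{equation}
Hence $\varphi$ induces an injective endomorphism of $P$. We denote its image by $H$, so that $H\le M\le P$ and $M$ is an HNN extension of $H*F(a,b)$.

Set $\kappa=z_2z_0^{-1}$, $u_2=v_2cv_2^{-1}$ and $u_3=v_3\kappa v_3^{-1}$. Define subgroups of $P$ by
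\[
C_0=\langle D,G,v_1,u_2,u_3\rangle,\qquad C_+=\langle\varphi^i(C_0)\mid i\ge0\rangle,\qquad E=\varphi(C_+)\le H.
\]
The aim of this section is to choose $\lambda$ so that its block words run through $M\setminus E$.

\begin{proposition}\label{prop:lambda}
There is a labeling $\lambda$ with the following properties.
\begin{enumerate}
\item The groups $M_i$ and $M$ are good.\smallskip
\item No two consecutive values of $\lambda$ are $\dia$, and no non-empty block word represents an element of $E$.\smallskip
\item For all $h_1,\dots,h_r\in M\setminus E$ there are blocks $[p_i,q_i]$ whose words represent the $h_i$, such that $\lambda(p_i-1)=\lambda(q_i)=\dia$ for all $i$ and $p_{i+1}=q_i+1$ for $i<r$.
\end{enumerate}
\end{proposition}

The proof uses several algorithms. Each of them can be written down from an \emph{arbitrary} labeling. The hypotheses below only affect whether it halts with the correct answer.

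Let $\A_0$ be the algorithm that solves the word problem in $M_0$ by free reduction. Let $\A_{i+1}$ be the algorithm for $M_{i+1}$ that combines Lemma~\ref{lem:xi}, normal forms in the free product $P_i$, and Lemma~\ref{lem:alg} with $\A_i$ as its oracle. If $M_0,\dots,M_{i-1}$ are good, then $\A_0,\dots,\A_i$ are total and correct. Under the same hypothesis,
\begin{equation}\label{eq:stable}
\A_j\text{ and }\A_{j+1}\text{ agree on words of length less than }2^j,\quad\text{for all }j<i.
\end{equation}
Indeed, for $j=0$ only the empty word is concerned. For $j>0$ the two algorithms differ only in their oracles $\A_{j-1}$ and $\A_j$. On a word of length $\ell$ they make queries of length at most $2(\ell/4)=\ell/2$, so \eqref{eq:stable} follows by induction.

Call a word $w$ over $\Sigma$ of length $\ell\ge1$ \newword{certified} if, for every $i\le\ell$ and every shorter word $w'$, the algorithm $\A_i$ halts on $w^{-1}w'$ and reports that it is non-trivial.

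\begin{lemma}\label{lem:good}
Suppose that every non-empty block word is certified. Then all $M_i$ and $M$ are good, and all $\A_i$ are total and correct. A word of length $\ell$ is trivial in $M$ if and only if $\A_\ell$ says so.
\end{lemma}

\begin{proof}
Suppose inductively that $M_0,\dots,M_{i-1}$ are good, so that $\A_0,\dots,\A_i$ are correct. Let $w$ be a block word of length $\ell\ge1$. If $i\le\ell$, then $w$ is geodesic in $M_i$ because it is certified. If $i>\ell$, then $w$ is geodesic in $M_\ell$ for the same reason. The words $w^{-1}w'$ have length less than $2\ell\le2^\ell$, so by \eqref{eq:stable} they remain non-trivial in $M_i$. Thus $M_i$ is good. The claims about $M$ follow from \eqref{eq:stable} by passing to the limit.
\end{proof}

In the situation of Lemma~\ref{lem:good} we can therefore solve the word problems of $M$ and $P$. Run the algorithm of Lemma~\ref{lem:alg} for $\Omega(M)$ on all words of length at most $\ell$. Let $\delta(\ell)$ be the largest $n$ such that a line $[h_i,n]$ appears in one of the outputs, or $0$ if there is none. The function $\delta$ is non-decreasing, and we have just given an algorithm for it. Call $\lambda$ \newword{sparse} if every block of length $\ell\ge1$ starts after $\delta(\ell)$.

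\begin{lemma}\label{lem:member}
From $\lambda$ one can compute an algorithm $\mathcal B$ such that, if every non-empty block word is certified and $\lambda$ is sparse, then $\mathcal B$ decides membership of $E$ in $M$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:xi}, deciding whether a word over $\Sigma$ of length $\ell$ lies in $E$ reduces to deciding whether a word over $X$ of length at most $\ell/8$ lies in $C_+$. We decide membership in $C_+$ by recursion on the length. Let $\xi$ be a word over $X$ of length $\ell\ge1$.

We have $C_+=\langle C_0,E\rangle$. Normal forms in the free product \eqref{eq:fix} therefore give
\begin{equation}\label{eq:Cplus}
C_+=\langle D,E\rangle*G*\langle v_1\rangle*\langle u_2\rangle*\langle u_3\rangle.
\end{equation}
Put $\xi$ in normal form. Its syllables in $\Omega(M)$ are given by words of length at most $\ell$. It lies in $C_+$ if and only if $v_2$ and $v_3$ occur only in pieces of the form $v_2c^iv_2^{-1}$ and $v_3\kappa^iv_3^{-1}$, and all its other syllables in $\Omega(M)$ lie in $\langle D,E\rangle$. We can test membership in $\langle c\rangle$ using the exponent sum of $c$ and the word problem. We can test membership in $\langle\kappa\rangle\le F(\Lambda)$ using Lemma~\ref{lem:alg}.

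To test whether a syllable lies in $\langle D,E\rangle=Q(E)\rtimes E$, write it as $\nu h$ by Lemma~\ref{lem:alg}. We need $h\in E$ and $\nu\in Q$. By Observation~\ref{obs:star}, we further need every leaf in the reduced word for $\nu$ to be $L_{h_i,\dia}$ or $L_{h_i,\dia'}$ with $h_i\in E$, and every line $[h_i,n]$ in it to be of the form \eqref{eq:QE}. The last condition says that $h_iw(n,n')\in E$ for some end $n'\in S_\dia\cup S_{\dia'}$ of the block containing $n$.

Since $n\le\delta(\ell)$ and $\lambda$ is sparse, that block has length less than $\ell$. So we are left with finitely many questions of membership in $E$, for words of length at most $2\ell$. These reduce to membership in $C_+$ for words of length at most $\ell/4$, and the recursion terminates.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lambda}]
Consider Turing machines $\mathcal P$ that from time to time print a string over $\Sigma\cup\{\dia\}$, at most one symbol per step. Define $\lambda_{\mathcal P}$ as follows. If $\mathcal P$ finishes printing a string at step $T\ge1$, write that string in the positions $T^2,T^2+1,\dots$. Give all other positions the value $*$. Such a string has length at most $T$, so distinct strings are separated by $*$. To find $\lambda_{\mathcal P}(n)$ we only need to simulate $\mathcal P$ for $n$ steps. Hence $\lambda_{\mathcal P}$ is a labeling for \emph{every} $\mathcal P$, and a description of it is computable from $\mathcal P$.

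By Kleene's recursion theorem \cite[Chapter~11]{Rog67}, there is a machine $\mathcal P$ that obtains its own code, constructs the algorithms above for $\lambda=\lambda_{\mathcal P}$, and then treats each non-empty finite sequence $(w_1,\dots,w_r)$ of non-empty words over $\Sigma$ in turn as follows.
\begin{enumerate}[label=\textup{(\arabic*)}]
\item It checks whether every $w_i$ is certified.
\item If so, it uses $\mathcal B$ to check whether every $w_i$ lies outside $E$.
\item If so, it computes $\delta(\ell)$ for the largest length $\ell$ of a $w_i$, and waits $\delta(\ell)$ steps. It then prints $\dia\,w_1^{\mathrm{rev}}\,\dia\cdots\dia\,w_r^{\mathrm{rev}}\,\dia$, where $w^{\mathrm{rev}}$ is $w$ written backwards.
\end{enumerate}

We do not yet know that these computations halt. However, every non-empty block word of $\lambda$ is one of the $w_i$ from a printed string, and so it is certified. Thus Lemma~\ref{lem:good} applies. This proves (i), and shows that step (1) and the computation of $\delta$ always halt with the correct answer. The waiting in step (3) now shows that $\lambda$ is sparse. By Lemma~\ref{lem:member}, step (2) also always halts with the correct answer.

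This proves (ii), and shows that $\mathcal P$ reaches every sequence. A non-empty word that is geodesic in $M$ is geodesic in every $M_i$, hence certified. So a string is printed for every sequence of geodesic words representing elements of $M\setminus E$, which proves (iii).
\end{proof}

\section{Proof of the main theorem}\label{sec:main}

Fix $\lambda$ as in Proposition~\ref{prop:lambda}, and form the ascending HNN extension
\[
A=\langle P,t\mid tgt^{-1}=\varphi(g)\ \ (g\in P)\rangle=\langle P_0,t\mid txt^{-1}=\varphi(x)\ \ (x\in X)\rangle.
\]
Let $\chi\colon A\to\Z$ be the exponent sum of $t$. If $g\in\ker\chi$, then $t^ngt^{-n}\in H$ for all large $n$.

\begin{lemma}\label{lem:A}
A $K(A,1)$-complex can be obtained from $BG$ by attaching finitely many $1$-cells and $2$-cells. Every finite subgroup of $A$ is conjugate into $G$.
\end{lemma}

\begin{proof}
Take the wedge of $BG$, the presentation complex of $K$, and circles $a,b,c,v_1,v_2,v_3$, and attach the cells of \eqref{eq:omega}. By Lemma~\ref{lem:omega}, the result $Y_0$ is a $K(P_0,1)$. Attach a circle $t$ and the cells $txt^{-1}=\varphi(x)$ to obtain a complex $Y$ with fundamental group $A$.

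The infinite cyclic cover of $Y$ given by $\chi$ is a bi-infinite chain of copies of $Y_0$. Let $Y_i$ consist of $i+1$ consecutive copies and the cells between them, with the $t$-edges collapsed. Then $Y_{i+1}$ arises from $Y_i$ by adding a new copy of $Y_0$, together with cells that identify each generator $x$ of the last copy with $\varphi(x)$ in the new one.

Suppose that $Y_i$ is a $K(P_i,1)$. Adding first the new circles $a,b,c$ and the identifying cells gives the standard aspherical complex for the HNN extension $\Xi(P_i)=M_{i+1}$. Adding the rest of the new copy gives a $K(P_{i+1},1)$, by Lemma~\ref{lem:omega}(ii). So all $Y_i$ are aspherical. Every compact subset of the cover lies in a finite chain of copies, so $Y$ is aspherical.

A finite subgroup of the fundamental group of a graph of groups is conjugate into a vertex group. So a finite subgroup of $A$ is conjugate into $P$, and being finitely presented it then lifts to some $P_i$. The group $K$ is torsion-free. By Lemma~\ref{lem:omega}(i), a finite subgroup of $P_i$ is therefore conjugate into $G$ or into $M_i$. In the second case it is trivial if $i=0$, and is conjugate into $P_{i-1}\le\Xi(P_{i-1})$ otherwise. By induction our subgroup is conjugate into some $\varphi^j(G)=t^jGt^{-j}$.
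\end{proof}

Set $C=\langle C_0,t\rangle$ and $u=tv_1t^{-1}$. Note that $E\le C$ and $u\in H$.

\begin{lemma}\label{lem:C}
We have $C=L_\dia*L_{\dia'}*G*F(t,u,u_2,u_3)$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:lambda}(ii), Lemma~\ref{lem:sub} and \eqref{eq:Cplus}, we have
\[
C_0=L_\dia*L_{\dia'}*G*F(v_1,u_2,u_3),\qquad C_+=C_0*\varphi(C_+).
\]
By induction the subgroups $\varphi^i(C_0)$, for $i\ge0$, generate their free product. An element of the kernel of $C_0*\langle t\rangle\to A$ has exponent sum zero in $t$. It is thus conjugate into the free product of the $t^iC_0t^{-i}$ with $i\ge0$, and so it is trivial. Finally, replace the free generator $v_1$ by $u$.
\end{proof}

Let $\sigma$ be the involution of $C$ that fixes $G$ pointwise, exchanges $L_\dia$ and $L_{\dia'}$ through $\tau_\dia^{\pm1}$, exchanges $t$ with $u$, and exchanges $u_2$ with $u_3$. Let $g\mapsto\bar g$ be an isomorphism from $A$ to a second copy $\bar A$. Define
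\[
\Gamma=A*_C\bar A,\qquad\text{where }\gamma\in C\text{ is identified with }\overline{\sigma(\gamma)}.
\]
The two copies play symmetric roles. In $\Gamma$ we have
\begin{equation}\label{eq:glue}
t=\bar u,\quad u=\bar t,\quad u_2=\bar u_3,\qquad z_n=\bar z_{n+1}\ \text{ and }\ \bar z_n=z_{n+1}\ \text{ for }n\in S_\dia.
\end{equation}

\begin{proposition}\label{prop:simple}
The group $\Gamma$ is simple.
\end{proposition}

\begin{proof}
Let $N$ be a non-trivial normal subgroup of $\Gamma$.

\medskip

\noindent\emph{Step 1: $N\cap C\ne\{1\}$.} We may assume that $N$ contains an element $g=g_r\cdots g_1$ with $r\ge1$, whose factors lie alternately in $A\setminus C$ and $\bar A\setminus C$. We first choose elements $\gamma_i=t^{-n_i}u^{-m_i}\in C$, for $0\le i\le r$, such that
\[
h_i=\gamma_i^{-1}g_i\gamma_{i-1}
\]
lies in $H$ when $g_i\in A$, and in $\bar H$ when $g_i\in\bar A$.

If $g_i\in A$, then $h_i=u^{m_i}(t^{n_i}g_it^{-n_{i-1}})u^{-m_{i-1}}$. Since $u\in H$, it suffices that $n_{i-1}-n_i=\chi(g_i)$ and that $n_i$ is large. These conditions concern disjoint pairs of indices, so we can choose all the $n_i$ to satisfy them. If $g_i\in\bar A$, then \eqref{eq:glue} gives
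\[
h_i=\bar t^{\,m_i}\,(\bar u^{\,n_i}g_i\bar u^{-n_{i-1}})\,\bar t^{-m_{i-1}}.
\]
Now it suffices that $m_{i-1}-m_i$ is the exponent sum of $\bar t$ in $g_i$ and that $m_i$ is large. Again we can arrange this for all such $i$ at once.

No $h_i$ lies in $C$. So after removing bars, the $h_i$ form a sequence in $M\setminus E$. Let $[p_i,q_i]$ be the blocks given by Proposition~\ref{prop:lambda}(iii). By \eqref{eq:lines}, $h_i$ conjugates $z_{p_i}$ to $z_{q_i}$ if $h_i\in H$, and conjugates $\bar z_{p_i}$ to $\bar z_{q_i}$ if $h_i\in\bar H$. By \eqref{eq:glue} we have $z_{q_i}=\bar z_{p_{i+1}}$ and $\bar z_{q_i}=z_{p_{i+1}}$, so these conjugations can be composed. Hence $h_r\cdots h_1=\gamma_r^{-1}g\gamma_0$ conjugates an element $d\in\{z_{p_1},z_{p_1-1}\}$ to an element $d'\in\{z_{q_r},z_{q_r+1}\}$.

Since $p_1<q_r$, the elements $d$ and $d'$ are distinct and non-trivial in $D$. Therefore $\gamma_0d\gamma_0^{-1}$ and $\gamma_rd'\gamma_r^{-1}$ are distinct elements of $D*F(t,u)\le C$. They are conjugate by $g$, so they are congruent modulo $N$.

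\medskip

\noindent\emph{Step 2: $\kappa\in N$ and $\bar\kappa\in N$.} The group $C$ has trivial center, so by Step~1, $N$ contains a non-trivial commutator of elements of $C$. Conjugating it by a power of $t$ gives a non-trivial $h\in N\cap H$. By normal forms in $H*F(a,b)\le M$, the elements $a^iha^{-i}$ with $i\ge1$ are distinct and lie outside $H$. Let $\ell_i$ be their lengths in $M$. These lengths are unbounded and satisfy $|\ell_{i+1}-\ell_i|\le2$. So $\ell_{i+1}-\ell_i\in\{1,2\}$ for some $i$.

By Proposition~\ref{prop:lambda}, each $a^iha^{-i}$ is represented by the word of a block $[p,p+\ell_i]$. Then \eqref{eq:lines} gives $z_{p+\ell_i}\equiv z_p$ modulo $N$. Conjugating by powers of $\eta$ gives $z_{n+\ell_i}\equiv z_n$ for all $n\in\N$. Thus, modulo $N$, the sequence $(z_n)$ has two periods that differ by $1$ or $2$. It follows that $z_2\equiv z_0$, that is, $\kappa\in N$. By symmetry $\bar\kappa\in N$.

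\medskip

\noindent\emph{Step 3: $N=\Gamma$.} The element $u_2=\bar u_3$ is conjugate both to $c$ and to $\bar\kappa$, so $c\in N$. Hence $N$ contains every $\varphi(x_i)=c\alpha_ic^{-1}\alpha_i^{-1}$. So it contains $H$ and $P=t^{-1}Ht$. By symmetry it contains $\bar P$. Finally, $t=\bar u\in\bar P$ and $\bar t=u\in P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:typeF} and its precise version]
The group $\Gamma$ contains $G$, is infinite, and is simple by Proposition~\ref{prop:simple}. By Lemma~\ref{lem:C}, the wedge of $BG$ with finitely many circles is a $K(C,1)$. Its double mapping cylinder with two copies of the complex $Y$ from Lemma~\ref{lem:A} is a $K(\Gamma,1)$. Since $\sigma$ fixes $G$, we can collapse the cylinder over $BG$. The result consists of two copies of $Y$ glued along $BG$, with one more $2$-cell for each circle. This proves (i). A finite subgroup of $\Gamma$ is conjugate into $A$ or $\bar A$, and $G=\bar G$, so (ii) follows from Lemma~\ref{lem:A}.

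The claims about finiteness properties are immediate from (i). The long exact sequence of the pair shows that restriction from $\Gamma$ to $G$ is an isomorphism on cohomology in degrees at least $3$, with any coefficients. Hence $\cd_R\Gamma\le\max\{\cd_RG,2\}$. Finally $\cd\Gamma\ge\cd G$, and $\cd\Gamma\ge2$ by Stallings' theorem \cite{Sta68}, since $\Gamma$ is finitely generated and not free.
\end{proof}

\section{Groups that are not finitely presented}\label{sec:rope}

We now pass from finitely generated to finitely presented groups. We use a variant of Higman's rope trick \cite{Hig61} in which $G$ is only multiplied by a free group. The input is the following consequence of \cite[Theorem~1.1]{BORS02}: every finitely generated group with solvable word problem is an undistorted subgroup of a finitely presented group with a computable isoperimetric function. Such an overgroup has solvable word problem, and membership of the subgroup in it is decidable.

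\begin{proposition}\label{prop:rope}
Every finitely generated group $G$ with solvable word problem embeds in a finitely presented group $G^+$ with solvable word problem, such that every finite subgroup of $G^+$ is conjugate into $G$ and $\cd G^+\le\max\{\cd G+1,3\}$.
\end{proposition}

\begin{proof}
Let $G^*$ be a finitely presented overgroup as above. Choose an epimorphism $\pi\colon F^*\to G^*$ from a free group of finite rank, such that a free factor $F\le F^*$ maps onto $G$. Set $R=F\cap\ker\pi$. The fiber product
\[
\Delta=\{(f,f')\in F^*\times F^*\mid\pi(f)=\pi(f')\}
\]
is finitely generated \cite{Mih58}, has decidable membership, and meets $F\times1$ in $R\times1$. So the double $T$ of $F^*\times F^*$ along $\Delta$ is finitely presented and torsion-free, has solvable word problem, and satisfies $\cd T\le3$. The two copies of $F\times1$ generate a subgroup $\Theta=F*_R\bar F$ of $T$, with $\cd\Theta\le2$.

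Membership of $\Theta$ in $T$ is decidable. Indeed, a reduced word with at least two syllables can only represent an element of $\Theta$ if its first syllable $(f,f')$ lies in $(F\times1)\Delta$. This means that $\pi(f)\pi(f')^{-1}\in G$, which we can decide. If it holds, we remove a left factor in $F\times1$, absorb the remaining element of $\Delta$ into the next syllable, and repeat. A single syllable lies in $\Theta$ if and only if it lies in $F\times1$.

Next let $Z=(G\times F)*_R\bar F$, where $R$ is identified with $1\times R$. Both $1\times F$ and the graph $\{(\pi(f),f)\mid f\in F\}$ are copies of $F$ containing $1\times R$. Together with $\bar F$, they generate two copies $\Theta_1$ and $\Theta_2$ of $\Theta$ in $Z$. A reduced word lies in $\Theta_i$ if and only if its syllables from $G\times F$ lie in the corresponding copy of $F$, so membership is decidable. Define
\[
G^+=T*_{\Theta=\Theta_1}Z*_{\Theta_2=\Theta}T.
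\]
This group has solvable word problem, and its finite subgroups are conjugate into $G$. The dimension of a graph of groups is at most the largest of the vertex dimensions and the edge dimensions plus one. This gives the bound on $\cd G^+$.

To present $G^+$, take finite presentations of the two copies of $T$, the identifications of the generators of $\Theta$, and the relations saying that the generators of $G$ commute with those of $F$. These are finitely many relations. For $r\in R$, the first copy of $T$ gives $(1,r)=\bar r$, and the second gives $(r,r)=\bar r$, where the first coordinate is read as a word in the generators of $G$. Hence $(r,1)=1$. So all the remaining relations of $Z$ are consequences.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Apply the precise version of Theorem~\ref{thm:typeF} to the group $G^+$ of Proposition~\ref{prop:rope}. The conditions in (i) and (ii) are necessary because they pass to finitely generated subgroups, and finitely presented simple groups have solvable word problem \cite{Kuz58}.
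\end{proof}

The rope trick does not produce higher finiteness properties, and this leaves two problems open.

\begin{question}\label{q:F}
Does every finitely generated group with solvable word problem and finite cohomological dimension embed in a simple group of type $\F$?
\end{question}

\begin{question}\label{q:Finfty}
Does every finitely generated torsion-free group with solvable word problem embed in a torsion-free simple group of type $\F_\infty$?
\end{question}

By the precise version of Theorem~\ref{thm:typeF}, each question is equivalent to the one obtained by replacing ``simple group'' with ``group with solvable word problem''. So simplicity is no longer an obstacle, and what remains in both cases is a form of Higman's embedding theorem.

\section{Embeddings of specific groups}\label{sec:examples}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The word problem in $\Aut(F_n)$ and $\Out(F_n)$ reduces to the word problem and the simultaneous conjugacy problem in $F_n$. Mapping class groups are automatic \cite{Mos95}, so they have solvable word problem too. Each of these groups has torsion-free subgroups of finite index, and all such subgroups are of type $\F$; see \cite{HV98}, \cite{CV86} and \cite{Iva02}, respectively. So $G$ is of type $\F_\infty$ and $\cd_\Q G<\infty$, and the first item follows from the precise version of Theorem~\ref{thm:typeF}. For $n\ge2$ we have $\cd_\Q\Aut(F_n)=2n-2$, since this is the virtual cohomological dimension and $\Aut(F_n)$ contains $\Z^{2n-2}$.

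The second item follows from Theorem~\ref{thm:typeF}, because braid groups and torsion-free hyperbolic groups are also of type $\F$ with solvable word problem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dim}]
Apply Theorem~\ref{thm:typeF} to $G=\Z^d$.
\end{proof}

\end{document}
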